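\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Constructions of rational models of four- and five-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nash conjectured that every closed connected manifold is the real locus of a rational variety. This fails for nonsingular projective varieties, and Benedetti and Marin proved it in dimension three for varieties with singularities. We prove the singular form of the conjecture in dimensions four and five. Every manifold of these dimensions is turned into an iterated algebraic blow-up of the sphere by two operations, and we show that they can be undone without changing the function field.
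\end{abstract}

\maketitle

\section{Introduction}

Algebraic models of manifolds go back to Nash \cite{Na}. By his work and that of Tognoli \cite{To}, every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set. Nash conjectured that a connected manifold can even be represented by a rational variety. Here a \emph{rational model} of a closed connected $n$-manifold $M$ is an irreducible real algebraic set $Y$ with the following property:

\medskip
$(\star)$ $Y$ is homeomorphic to $M$, and its function field is $\R(x_1,\dots,x_n)$.
\medskip

No extra component and no extra part of lower dimension is allowed in $Y$. Being compact, $Y$ is biregular to the whole real locus of a projective variety birational to $\mathbb{P}^n$ (cf. \cite[Chapter II]{AK2}).

Nonsingular rational models often do not exist. This was shown by Comessatti for $n=2$ and by Koll\'ar \cite{K1} for $n=3$. In higher dimensions there is the following obstruction (cf. \cite{Kh}).

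\begin{theorem}[Viterbo]\label{Vit}
A closed negatively curved manifold of dimension at least three is not diffeomorphic to a nonsingular rational real algebraic set.
\end{theorem}

So one must give up projectivity or smoothness. In dimension three either concession is enough. Koll\'ar \cite{K2} realized every closed connected $3$-manifold by a smooth real Moishezon threefold bimeromorphic to $\mathbb{P}^3$, and the singular case had been settled in \cite{BM}.

\begin{theorem}[Benedetti and Marin]
Every closed connected $3$-manifold has a rational model.
\end{theorem}

The topological side of this theorem, proved in \cite{AK1} and \cite{BM}, was later extended to all dimensions in \cite{Mi}.

\begin{theorem}[Mikhalkin]\label{Mik}
Any two closed connected smooth manifolds of the same dimension are related by finitely many blow-ups and blow-downs along closed smooth submanifolds.
\end{theorem}

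Theorem \ref{Mik} does not produce rational models, for two reasons. A smooth center need not be isotopic to a nonsingular algebraic one (cf. \cite{Be}). More seriously, to contract a divisor algebraically one needs a regular map from the divisor to the new center, and a fixed rational variety has no evident supply of such maps. The accounts \cite{K2} and \cite{Ma} go no further than dimension three, and to our knowledge the following has been open for every $n\ge4$.

\begin{problem}[the singular Nash conjecture]\label{Prob}
Does every closed connected smooth $n$-manifold have a rational model?
\end{problem}

We answer it in the next two dimensions.

\begin{theorem}\label{Main}
Every closed connected smooth manifold $M$ of dimension $n=4$ or $5$ has a rational model $Y$. It can be chosen nonsingular outside an algebraic subset of dimension at most $n-2$, and semialgebraically homeomorphic to a nonsingular algebraic set diffeomorphic to $M$.
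\end{theorem}

There is no hypothesis on orientability or on the fundamental group. With Theorem \ref{Vit} we get examples where the singularities cannot be removed.

\begin{corollary}
Every closed connected hyperbolic manifold of dimension four or five has a rational model, although it is not diffeomorphic to a nonsingular one.
\end{corollary}

The plan of the proof resembles Nishimura's construction of $3$-dimensional small covers \cite{N}. He reduces every colored polytope to a few basic ones and keeps only two operations. The others are eliminated by writing them as compositions, as Kuroki \cite{Ku} had begun to do. He also observes that the obstacles to blowing down disappear in a slightly wider category. We keep the two operations which, for small covers, cut a vertex and cut an edge of the polytope, and our wider category is that of singular varieties.

The sections are arranged in the following way. Section 2 collects the algebraic facts that we quote and defines the basic varieties. Section 3 introduces the operations and the identities between them. In Section 4 we eliminate all other operations from Theorem \ref{Mik} and obtain the next result.

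\begin{theorem}\label{Two}
Let $M$ be a closed connected smooth manifold of dimension $n=4$ or $5$. By blowing up only points and connected submanifolds of codimension two, $M$ can be made diffeomorphic to an algebraic set which is obtained from $S^n$ by algebraic blow-ups along nonsingular centers and all of whose mod $2$ homology is algebraic.
\end{theorem}

In Section 5 we undo these operations and prove Theorem \ref{Main}. The contraction is first made regular on a covering of odd degree. We then show that, in general position, its irrationality is so sparse that it can be absorbed by changing the algebraic structure of the centers. Section 6 comments on dimensions $n\ge6$, which we do not settle.

\section{Basics of real algebraic sets}

Manifolds and submanifolds are smooth, closed and connected unless we say otherwise. Homology and cohomology have coefficients in $\mathbb{Z}_2$. Algebraic sets are real, and regular maps are as in \cite{BCR}. We write $S_\C$ for the complex Zariski closure of an algebraic set $S$, and $\R(S)$ for its function field when it is irreducible. A \emph{regular diffeomorphism} is a regular map which is a diffeomorphism; its inverse need not be regular.

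A compact nonsingular algebraic set is \emph{totally algebraic} if each homology class is represented by an algebraic subset. Algebraic classes are preserved by cup products and by pull-backs and push-forwards under regular maps. Hence the following are totally algebraic: a product of two totally algebraic sets, a nonsingular set with a regular diffeomorphism onto one, and the blow-up of one along a totally algebraic center. Every bordism class of a totally algebraic set is represented by a regular map \cite{AK2}. This is the hypothesis needed in (2) and (3) below.

\begin{theorem}\label{Known}
Let $W$ be totally algebraic of dimension $n$.
\begin{enumerate}
\item {\rm (\cite{Th}, \cite{AK2})} Every manifold of dimension at most five is diffeomorphic to a totally algebraic set.
\item {\rm (\cite{BT}, \cite[Theorem 2.8.4]{AK2})} Given a smooth map $g:N\to W$ and a $C^\infty$ neighborhood of it, $N$ has the structure of a nonsingular algebraic set for which the neighborhood contains a regular map. Suppose that a submanifold $L$ already has such a structure, with $g|_L$ regular and $TN|_L$ algebraic. Then $N$ can be chosen to contain $L$ as a nonsingular algebraic subset.
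\item {\rm (\cite[Theorem 0.6]{Be})} A submanifold of $W$ of dimension less than $n/2$ is moved onto a nonsingular algebraic subset by an arbitrarily small isotopy.
\item {\rm (\cite[Chapter 12]{BCR}, \cite{BD})} Every line bundle on $W$ is algebraic, and every class in $H^2(W)$ is $w_2$ of an algebraic bundle with $w_1=0$. A bundle stably isomorphic to an algebraic bundle is algebraic. A smooth section of an algebraic bundle which vanishes on a nonsingular algebraic subset is a limit of algebraic sections vanishing on it.
\end{enumerate}
\end{theorem}

A set is \emph{constructible} if it is a finite union of Zariski locally closed sets. A map on it is \emph{piecewise regular} if it is regular on each member of some such finite partition. Compositions of piecewise regular maps are piecewise regular.

\begin{theorem}\label{Known2}
Let $A$ be an algebraic subset of a compact algebraic set $W$.
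\begin{enumerate}
\item {\rm (\cite{KN})} A continuous piecewise regular function on $A$ extends to a continuous function on $W$ which is regular on $W\setminus A$.
\item {\rm (\cite[Proposition 2.6.1]{AK2})} Let $p:A\to B$ be a regular map to a compact algebraic set. Then $W\cup_pB$ is an algebraic set, in such a way that the maps from $W$ and $B$ are regular and $W\setminus A$ is mapped biregularly onto a Zariski open subset.
\end{enumerate}
\end{theorem}

\begin{definition}[basic sets]
An algebraic set is \emph{basic} if it is obtained from $S^n$ by successive blow-ups along connected, nonsingular, totally algebraic centers.
\end{definition}

A basic set is connected, nonsingular, rational and totally algebraic. The next lemma is due to Gromov \cite{G} over $\C$ (see also \cite{BB}); we include the real case.

\begin{lemma}\label{Spray}
For a basic set $X$ there is a rational map $\Phi:X\times\R^r\dashrightarrow X$, regular along $X\times\{0\}$, such that $\Phi(x,0)=x$ and $v\mapsto\Phi(x,v)$ is a submersion at $v=0$ for every $x\in X$.
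\end{lemma}

\begin{proof}
First, $X$ is covered by Zariski open sets biregular to Zariski open subsets of $\R^n$. This holds for $S^n$. Let $Z$ be a nonsingular center of codimension $c$ in such a chart, and let $\xi$ be a normal direction at $z\in Z$. A general linear projection to $\R^{n-c+1}$ maps a Zariski neighborhood of $z$ in $Z$ biregularly onto an open part of a hypersurface $h=0$, with $dh(\xi)\ne0$. In adapted linear coordinates $(u,w)$ the ideal of $Z$ near $z$ is generated by $h(u)$ and the entries of $w-\varphi(u)$, with $\varphi$ regular. Then $(u,(w-\varphi(u))/h(u))$ is a chart of the blow-up at $(z,\xi)$.

Now let $\chi:U\to\R^n$ be a chart of $X\subset\R^m$, and let $\rho$ be a regular function with zero set $X\setminus U$. We have $\chi^{-1}(\chi(x)+w)=x+c/(1+b)$, where $b$ and $c$ are polynomials in $w$ without constant term whose coefficients are regular on $U$. Substitute $w=\rho(x)^kv$. For large $k$ all coefficients become regular on $X$. The resulting map $\Phi_U(x,v)$ is regular along $X\times\{0\}$, fixes $x$ for $v=0$, and is submersive in $v$ when $x\in U$. Compose these maps over a finite cover by charts, using independent parameters.
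\end{proof}

\begin{definition}[defective subsets]
Let $q:\Gamma\to X$ be an injective regular map. An irreducible algebraic subset $S\subset\Gamma$ is \emph{defective} if $q$ is not birational from $S$ to the Zariski closure of $q(S)$.
\end{definition}

\begin{example}
For $q(x,y)=(x^3+x,y)$ on $\R^2$, the plane and the lines $y=\mathrm{const}$ are defective. The lines $x=\mathrm{const}$ are not.
\end{example}

\begin{lemma}\label{Parity}
The degree of $q$ on a defective subset is at least three. Every algebraic subset of $\Gamma$ has a finite partition into irreducible Zariski locally closed sets, each of which is mapped onto a Zariski locally closed set, biregularly unless its closure is defective. In particular its image is constructible.
\end{lemma}

\begin{proof}
Let $S$ be irreducible, $T$ the Zariski closure of $q(S)$, and $\delta=[\R(S):\R(T)]$. Over a dense Zariski open subset $T^\circ\subset T$ each complex fiber has exactly $\delta$ points. The number of real ones is at most one and is congruent to $\delta$ mod $2$. Since $q(S)$ meets $T^\circ$, the degree $\delta$ is odd and $T^\circ\subset q(S)$. If $\delta=1$ we shrink $T^\circ$ so that $q$ is biregular over it. Now use induction on the dimension.
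\end{proof}

\section{Operations on manifolds and algebraic sets}

We write $\pi:\Bl_ZN\to N$ for the blow-up of a manifold along a submanifold $Z$ of codimension at least two. A tilde denotes a strict transform.

\begin{definition}[the two operations]
The first operation is the blow-up at a point, that is, the connected sum with $\R P^n$. The second is the blow-up along a connected submanifold of codimension two. A \emph{tower} is a composition of diffeomorphisms and projections of blow-ups of these two kinds. We write $N'\succeq N$ if there is a tower $N'\to N$.
\end{definition}

We say that a bundle $\E$ \emph{cuts out} $Z$ if $Z$ is the zero set of a smooth section of $\E$ transverse to zero. A submanifold cut out by a sum of two line bundles is called a \emph{complete intersection}.

\begin{lemma}\label{Id}
Let $C$ and $Z$ be submanifolds of $N$.
\begin{enumerate}
\item If $C$ and $Z$ are transverse, then $\Bl_{\tilde Z}\Bl_CN=\Bl_{\tilde C}\Bl_ZN$ over $N$.
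\item If $C\subsetneq Z$, then $\Bl_{\tilde Z}\Bl_CN=\Bl_{\pi^{-1}(C)}\Bl_ZN$ over $N$. The center $\pi^{-1}(C)$ has codimension two when $C$ is a hypersurface in $Z$.
\item If $C\subsetneq Z$ and $\E$ cuts out $Z$, then $\pi^*\E\otimes\Lambda$ cuts out $\tilde Z$, where $\Lambda$ is the line bundle of the exceptional divisor of $\Bl_CN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally $C$ and $Z$ are coordinate subspaces. In (1) and (2) both sides are the closure of $N\setminus(C\cup Z)$ in $\Bl_CN\times_N\Bl_ZN$. For (3), divide the section by the equation of the exceptional divisor.
\end{proof}

\begin{lemma}\label{Trans}
Let $f:N'\to N$ be a tower and $Z\subset N$ a submanifold. Then $f$ is homotopic to a tower $f'$ transverse to $Z$ such that $Z'=f'^{-1}(Z)$ is connected and $f'$ is covered by a tower $\Bl_{Z'}N'\to\Bl_ZN$.
\end{lemma}

\begin{proof}
For a single blow-up, make its center $C$ transverse to $Z$ by an isotopy and apply Lemma \ref{Id}(1). The new center $\tilde C$ is connected and has the same dimension as $C$. The general case follows by induction.
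\end{proof}

The blow-up of a circle in a $5$-manifold is not one of our operations. The next lemma completes it to a tower using only very simple centers.

\begin{lemma}\label{Circle}
Let $J$ be a disjoint union of circles with trivial normal bundles in a $5$-manifold $N$. There is a manifold $N_2$, obtained from $\Bl_JN$ by successive blow-ups along complete intersections, such that the composite $N_2\to N$ is a tower.
\end{lemma}

\begin{proof}
We work in a tubular neighborhood of each circle separately, so let $J$ be one circle with neighborhood $J\times\R^4$. Choose a round $2$-sphere $Q\subset\R^4$ and a round circle $c$ with $0\in c\subset Q$. The submanifold $Z_1=J\times Q$ is cut out by two functions on $N$.

In $N_1=\Bl_{Z_1}N$ let $B$ and $Z_2$ be the preimages of $J$ and $J\times c$. Then $Z_2$ is cut out by the equation of the exceptional divisor and one function, and $B$ is a hypersurface in $Z_2$. Put $N_2=\Bl_{\tilde Z_2}\Bl_BN_1$. By Lemma \ref{Id}(2), $N_2\to\Bl_{Z_2}N_1\to N_1\to N$ is a tower, and $\Bl_BN_1=\Bl_{\tilde Z_1}\Bl_JN$. By Lemma \ref{Id}(3), both $\tilde Z_1$ and $\tilde Z_2$ are complete intersections.
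\end{proof}

Our last operation is a contraction. It extends Theorem \ref{Known2}(2) to constructible sets.

\begin{lemma}\label{Glue}
Let $X$ be a compact constructible set, $D\subset X$ a closed constructible subset, and $p:D\to B$ a continuous piecewise regular map to a compact algebraic set. Then $X\cup_pB$ is an algebraic set $Y$, in such a way that $X\to Y$ and $B\to Y$ are piecewise regular.

If $X$ is an irreducible nonsingular algebraic set and the Zariski closure $\overline D$ of $D$ is a proper subset, then we may also require that $X\setminus\overline D$ is mapped biregularly onto a Zariski open subset of $Y$.
\end{lemma}

\begin{proof}
We use induction on $d=\dim(X\setminus D)$; the case $X=D$ is trivial. Let $X^\sharp$ be the union of the $d$-dimensional irreducible components of the Zariski closure of $X\setminus D$. Choose an algebraic set $Z$ of dimension less than $d$ such that $X^\circ=X^\sharp\setminus Z$ is nonsingular and
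\[
X^\circ\subset X\setminus D\subset X^\circ\cup Z .
\]
Under the additional hypothesis we take $Z=\overline D$. The set $X_1=X\setminus X^\circ=D\cup(X\cap Z)$ is compact and constructible. By induction $B_1=X_1\cup_pB$ is an algebraic set, say in $\R^k$, and $p_1:X_1\to B_1$ is continuous and piecewise regular.

Take a resolution $\tau:W\to X^\sharp$ which is an isomorphism over $X^\circ$. The preimage of $X^\circ$ is dense in $W$, so $\tau(W)\subset X$ and $W$ is compact. The algebraic set $A=\tau^{-1}(Z)$ is mapped into $X_1$. By Theorem \ref{Known2}(1), $p_1\tau|_A$ extends to a continuous map $W\to\R^k$ which is regular outside $A$. By Hironaka's elimination of indeterminacy, this map becomes regular after blow-ups of $W$ over $A$. So we may assume that $p_1\tau:A\to B_1$ is regular. Theorem \ref{Known2}(2) now applies to $W\cup_{p_1\tau}B_1=X\cup_pB$.
\end{proof}

\section{Constructions of basic sets}

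From now on $n=4$ or $5$. Let $\D$ be the class of $n$-manifolds $N$ such that $X\succeq N$ for some basic set $X$. If $N'\in\D$ and $N'\succeq N$, then $N\in\D$. We shall show that $\D$ is closed under all blow-ups and blow-downs.

We start with the preparation of a center. A \emph{step} on a pair $(X,Z)$, with $X$ basic, consists of an ambient isotopy followed by the blow-up of a connected, nonsingular, totally algebraic subset properly contained in $Z$. The submanifold $Z$ is replaced by its strict transform.

\begin{proposition}\label{Clean}
Let $X$ be basic and let $Z\subset X$ be a submanifold with $2\le\dim Z\le n-2$. Finitely many steps lead to a pair $(X',Z')$ such that $H^1(X')\to H^1(Z')$ is onto and there is a tower $\Bl_{Z'}X'\to\Bl_ZX$. Its composite with the projection to $X$ is homotopic to the algebraic blow-down $\Bl_{Z'}X'\to X'\to X$.

If $n=5$ and $\dim Z=2$, then $Z'$ is isotopic to a nonsingular totally algebraic subset.
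\end{proposition}

\begin{proof}
Suppose that a class of $H^1(Z)$ is not a restriction. It is dual to a connected hypersurface $C\subset Z$. Assume for the moment that $C$ is isotopic to a nonsingular totally algebraic subset, and take the step with center $C$. Then $\tilde Z\cong Z$ meets the exceptional divisor transversally along $C$, so the cokernel of the restriction map becomes smaller. By Lemma \ref{Id}(2), $\Bl_{\tilde Z}\Bl_CX\succeq\Bl_ZX$.

(1) Let $\dim Z=2$. Then $C$ is a circle, and the assumption holds by Theorem \ref{Known}(3). We finish by induction on the cokernel. If $n=5$, Theorem \ref{Known}(3) also makes $Z'$ algebraic, and it is totally algebraic because $H^1(Z')$ consists of restrictions.

(2) Let $\dim Z=3$, so that $n=5$. We first apply (1) to the surface $C$, blowing up circles $\gamma\subset C$ until the assumption holds. Such a step adds to $H^1(Z)$ only the restriction of the exceptional divisor. It changes neither the cokernel nor the class of $C$ in the cokernel.

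Write $T(X,C,Z)=\Bl_{\tilde Z}\Bl_CX$. It remains to check that $T(\Bl_\gamma X,\tilde C,\tilde Z)\succeq T(X,C,Z)$. By Lemma \ref{Id}(2), $\Bl_{\tilde C}\Bl_\gamma X$ is the blow-up of $\Bl_CX$ along the preimage of $\gamma$, which has codimension two. This preimage is transverse to the strict transform of $Z$, since the latter meets the exceptional divisor transversally in a section over $C$. So Lemma \ref{Id}(1) gives the required tower.

The assertion on the homotopy class holds because the identities of Lemma \ref{Id} commute with the projections, and all other maps used are isotopic to the identity.
\end{proof}

\begin{proposition}\label{Cut}
Let $X$ be basic and let $Z\subset X$ be cut out by an algebraic bundle $\E$ of rank two. Then there is a tower $X'\to\Bl_ZX$, with $X'$ basic, whose composite with the projection to $X$ is homotopic to a regular map.
\end{proposition}

\begin{proof}
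By Lemma \ref{Id}(3) the hypothesis survives the steps of Proposition \ref{Clean}. So we may assume that $H^1(X)\to H^1(Z)$ is onto. If $n=5$, choose disjoint circles in $Z$ generating $H_1(Z)$, and make them nonsingular algebraic curves by an ambient isotopy.

Approximate the section of $\E$ by an algebraic section, vanishing on these curves when $n=5$. Its zero set $Z_1$ is nonsingular and isotopic to $Z$. The group $H^1(Z_1)$ consists of restrictions, and for $n=5$ the group $H_1(Z_1)$ is generated by algebraic curves. Hence $Z_1$ is totally algebraic, and $X'=\Bl_{Z_1}X$ is basic.
\end{proof}

\begin{lemma}\label{Bundle}
For every vector bundle $\E$ on a basic set $X$ there is a tower $f:X'\to X$, with $X'$ basic, such that $f^*\E$ is algebraic.
\end{lemma}

\begin{proof}
By Theorem \ref{Known}(4) there is an algebraic bundle $\F$ with the same $w_1$ and $w_2$ as $\E$. The stable class $\E-\F$ is classified by a map to $B\mathrm{Spin}$. The generator $S^4\to B\mathrm{Spin}$ is $5$-connected, since $\pi_5(B\mathrm{Spin})=0$. As $n\le5$, the class $\E-\F$ is pulled back from $S^4$ by a smooth map $g$.

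Let $J$ be the preimage of a regular value of $g$. It is a finite set or a union of framed circles, and after an isotopy $\Bl_JX$ is basic. The map $g$ lifts to a map from $\Bl_JX$ to the blow-up $\R P^4$ of $S^4$. The group $\widetilde{KO}(\R P^4)$ is finite cyclic, generated by the tautological line bundle \cite{Ad}. Therefore on $\Bl_JX$ the bundle $\E$ is stably the sum of $\F$ and line bundles. By Theorem \ref{Known}(4) it suffices to find a tower $f:X'\to X$, with $X'$ basic, which factors through $\Bl_JX$ and is homotopic to a regular map.

For $n=4$ take $X'=\Bl_JX$. For $n=5$ take $N_2\to\Bl_JX$ from Lemma \ref{Circle}. A transverse preimage of a complete intersection is a complete intersection, and all line bundles on a basic set are algebraic. So we can apply Lemma \ref{Trans} and Proposition \ref{Cut} to the centers of $N_2\to\Bl_JX$ one after another. This gives a basic set $X'$ and a tower $X'\to N_2$ whose composite to $X$ is homotopic to a regular map. That composite is a tower by Lemma \ref{Circle}.
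\end{proof}

\begin{proposition}\label{Up}
If $N\in\D$ and $Z\subset N$ is a submanifold, then $\Bl_ZN\in\D$.
\end{proposition}

\begin{proof}
By Lemma \ref{Trans} we may assume that $N=X$ is basic. If $\dim Z\le1$, then $\Bl_ZX$ is diffeomorphic to a basic set by Theorem \ref{Known}(3). If $n=5$ and $\dim Z=2$, use the last assertion of Proposition \ref{Clean}.

There remains the case of codimension two. Let $\nu$ be the normal bundle. By Proposition \ref{Clean} we may assume that $\det\nu$ is the restriction of a line bundle $\Lambda$ on $X$. On the boundary of a tubular neighborhood of $Z$, the tautological section splits the pull-back of $\nu$ as $\R\oplus\Lambda$. Gluing this pull-back to $\R\oplus\Lambda$ outside the neighborhood, we get a bundle $\E$ on $X$ which cuts out $Z$.

Take $f:X'\to X$ from Lemma \ref{Bundle}, and $Z'\subset X'$ from Lemma \ref{Trans}. Then $Z'$ is cut out by the algebraic bundle $f^*\E$. By Proposition \ref{Cut} we have $\Bl_{Z'}X'\in\D$, and $\Bl_{Z'}X'\succeq\Bl_ZX$.
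\end{proof}

\begin{proposition}\label{Down}
If $B\subset N$ is a submanifold and $\Bl_BN\in\D$, then $N\in\D$.
\end{proposition}

\begin{proof}
This is clear if $B$ is a point or has codimension two. For $1\le\dim B\le n-3$ we use descending induction on $\dim B$.

(1) Suppose that the normal bundle $\nu$ contains $\R\oplus\Lambda$ for a line bundle $\Lambda$. The circles $(a-1)^2+|\lambda|^2=1$ in the fibers of $\R\oplus\Lambda$ form a submanifold $Z$ containing $B$ as a hypersurface. By Proposition \ref{Up}, $\Bl_{\tilde Z}\Bl_BN\in\D$. By Lemma \ref{Id}(2) it follows that $\Bl_ZN\in\D$. Hence $N\in\D$ by induction. This covers the case of a circle, since $\nu$ has rank at least three.

(2) Otherwise $n=5$ and $B$ is a surface. Write $\nu=\R\oplus\nu'$, and choose a section of $\nu'$ with a finite set $P$ of transverse zeros. Let $\Lambda$ be the line bundle of the exceptional divisor of $\Bl_PN$. The normal bundle of $\tilde B$ is $\Lambda\oplus(\pi^*\nu'\otimes\Lambda)$, and the second summand has a nowhere vanishing section. So (1) applies to $\tilde B\subset\Bl_PN$. Now $\Bl_{\tilde B}\Bl_PN$ is a blow-up of $\Bl_BN$ by Lemma \ref{Id}(2), so it lies in $\D$. Thus $\Bl_PN\in\D$, and $N\in\D$.
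\end{proof}

Since $S^n\in\D$, Theorem \ref{Mik} together with Propositions \ref{Up} and \ref{Down} gives the following, which contains Theorem \ref{Two}.

\begin{theorem}\label{All}
For every manifold $M$ of dimension four or five there is a tower $X\to M$ with $X$ basic.
\end{theorem}

\section{Constructions of rational models}

Fix $M$, and a basic set $X\succeq M$. We first make the tower regular, at the cost of passing to a finite extension of $\R(X)$.

\begin{proposition}\label{Cover}
There are nonsingular algebraic sets $\Gamma$ and $V$, with $V$ diffeomorphic to $M$, a regular diffeomorphism $q:\Gamma\to X$, a regular surjection $F:\Gamma\to V$, and an algebraic subset $\Sigma\subset V$ of dimension at most $n-2$, such that:
\begin{enumerate}
\item $F$ is injective outside $G=F^{-1}(\Sigma)$, and $\dim G\le n-1$;
\item each irreducible component of $G$ of dimension $n-1$ has image of dimension $n-2$ or $0$.
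\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=N_0,N_1,\dots,N_s\cong X$ be the stages of the tower. Take a totally algebraic set $\Gamma_0=V$ diffeomorphic to $M$. We construct totally algebraic sets $\Gamma_i\cong N_i$ and regular surjections $F_i:\Gamma_i\to V$, each a composition of algebraic blow-ups and regular diffeomorphisms. We also keep the property that the image of each irreducible hypersurface has dimension $n-1$, $n-2$ or $0$.

Suppose that $\Gamma_i$ is given, and let $Z\subset\Gamma_i$ be the next center. If it is a point, blow it up. Otherwise move $Z$ so that it contains a point where $F_i$ is a local diffeomorphism. Let $T$ be a totally algebraic set diffeomorphic to $Z$. Theorem \ref{Known}(2), applied to $Z\to\Gamma_i\times T$, gives a totally algebraic set $L$ and a regular embedding $L\to\Gamma_i$ close to $Z$. The pull-back of $T\Gamma_i$ to $L$ is algebraic. So the relative part of the same theorem, applied to the identity of $\Gamma_i$, gives a regular diffeomorphism $\Gamma_i'\to\Gamma_i$, close to the identity, such that $\Gamma_i'$ contains $L$ as an algebraic subset. Put $\Gamma_{i+1}=\Bl_L\Gamma_i'$.

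The exceptional divisor is connected and nonsingular, hence irreducible, and its image in $V$ has dimension $n-2$ (or $0$ for a point). The image of any other irreducible hypersurface has the same dimension as the image of the corresponding hypersurface of $\Gamma_i$. This completes the induction.

Finally apply Theorem \ref{Known}(2) to the graph of a diffeomorphism $\Gamma_s\to X$. We get $\Gamma$ with regular diffeomorphisms onto $\Gamma_s$ and $X$. Let $\Sigma$ be the Zariski closure of the union of the images of the centers.
\end{proof}

The map $Fq^{-1}:X\to V$ is the contraction that we want. It fails to be piecewise regular because of the defective subsets of $q$. The key point is that these can be made to lie over $\Sigma$ like sections.

\begin{proposition}\label{Generic}
The map $q$ can be chosen with the following property. If $S,S'\subset G$ are defective, and $F(S)$ and $F(S')$ have the same Zariski closure $\Delta$ of positive dimension, then $S=S'$ and $F:S\to\Delta$ is birational.
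\end{proposition}

\begin{proof}
(1) \emph{The perturbation.} Take $\Phi$ from Lemma \ref{Spray}. Let $\Omega\subset\Gamma_\C\times\C^r$ be the Zariski open set of pairs $(\gamma,v)$ where $\Phi(q(\gamma),v)$ is defined, is a nonsingular point of $X_\C$, and depends submersively on $v$. It contains $\Gamma\times\{0\}$. Let $P$ be the space of polynomial maps of degree at most eight from the ambient space of $\Gamma_\C$ to $\C^r$. For $t\in P$ put
\[
q_t(\gamma)=\Phi(q(\gamma),t(\gamma))\quad\text{on}\quad\Omega_t=\{\gamma\mid(\gamma,t(\gamma))\in\Omega\}.
\]
If $t$ is real and small, then $\Gamma\subset\Omega_t$ and $q_t:\Gamma\to X$ is a regular diffeomorphism. Such $t$ are Zariski dense in $P$.

A \emph{triple} means three distinct points of $\Omega_t$ with the same value of $q_t$. The values of $t$ at nine distinct points can be prescribed freely. Hence, for $l\le3$, it imposes $2nl$ independent conditions on $t$ that $3l$ given distinct points form $l$ given triples. Counting dimensions in $W\times P$, we obtain:

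\medskip
$(\ast)$ Let $W$ be a constructible set of $3l$-tuples of distinct points of $\Gamma_\C$. For general $t$, those members of $W$ which consist of $l$ consecutive triples form a set of dimension at most $\dim W-2nl$.
\medskip

(2) \emph{Four configurations.} Let $G'$ be the union of the components of $G$ on which $F$ is not constant. By Proposition \ref{Cover}(2) there is a Zariski open subset $G^\circ\subset G'_\C$, on which $F$ is regular with fibers of dimension at most one, whose complement $H$ has dimension at most $n-2$. The pairs in $G^\circ$ with the same value of $F$ form a set of dimension at most $n$.

We apply $(\ast)$ to the configurations below. Here $g$, $h$ and $k$ denote pairwise disjoint triples in $G^\circ$.
\[
\begin{array}{lll}
 &\text{configuration}&\text{dimension at most}\\[2pt]
\text{(i)}&\text{a triple in }H&3(n-2)-2n=n-6\\
\text{(ii)}&F(g_1)=F(g_2)&n+(n-1)-2n=-1\\
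\text{(iii)}&F(g_1)=F(h_1),\ F(g_2)=F(h_2)&2n+2(n-1)-4n=-2\\
\text{(iv)}&F(g_1)=F(h_1),\ F(g_2)=F(k_1)&2n+5(n-1)-6n=n-5
\end{array}
\]
Since $n\le5$, we can fix a small real $t$ for which (i), (ii) and (iii) do not occur and (iv) occurs only finitely often. Replace $q$ by $q_t$.

(3) \emph{The conclusion.} Let $S$ and $S'$ be as in the statement. They lie in $G'$. By Lemma \ref{Parity} a general point of $S_\C$ belongs to a triple in $S_\C$. As (i) does not occur, $S_\C\not\subset H$, and likewise for $S'$. So $U_0=(S_\C\cup S'_\C)\cap G^\circ\cap\Omega_t$ is open and dense in $S_\C\cup S'_\C$.

Suppose that the conclusion fails. Then a general fiber of $F$ on any dense open subset of $U_0$ has at least two points. We can therefore choose dense open subsets $U_0\supset U_1\supset U_2\supset U_3$ such that each point of $U_{i+1}$ belongs to a triple in $U_i$, and shares its value of $F$ with another point of $U_i$.

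Take any $g_1\in U_3$ and complete it to a triple $g$ in $U_2$. Choose $h_1\ne g_1$ and $k_1\ne g_2$ in $U_1$ with $F(h_1)=F(g_1)$ and $F(k_1)=F(g_2)$. Complete them to triples $h$ and $k$ in $U_0$. Since (ii) does not occur, $q(h_1)$ and $q(k_1)$ differ from $q(g_1)$. For the same reason $F(g_1)\ne F(g_2)$, so $h_1\ne k_1$. Since (iii) does not occur, $q(h_1)\ne q(k_1)$. Thus $g$, $h$ and $k$ are disjoint and form a configuration (iv). But $U_3$ is infinite, which is a contradiction.
\end{proof}

Fix such a $q$ and put $f=Fq^{-1}:X\to V$. For an algebraic subset $\Delta\subset\Sigma$, the set $f^{-1}(\Delta)$ is compact and constructible by Lemma \ref{Parity}. We now change the algebraic structure of $\Sigma$. Wherever a defective subset $S$ dominates a subvariety, the function field of that subvariety is replaced by the smaller field of $q(S)$.

\begin{proposition}\label{Pinch}
For every algebraic subset $\Delta\subset\Sigma$ there is a homeomorphism $\sigma$ of $\Delta$ onto an algebraic set $\Delta'$ such that both $\sigma$ and $\sigma f:f^{-1}(\Delta)\to\Delta'$ are piecewise regular.
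\end{proposition}

\begin{proof}
We use induction on $d=\dim\Delta$. If $\Delta$ is finite, take the identity. Let $d\ge1$, and let $\Delta_j$ be the irreducible components of dimension $d$. Partition $F^{-1}(\Delta)$ into sets $S_\alpha^\circ$ as in Lemma \ref{Parity}, with Zariski closures $S_\alpha$.

Let $I$ be the set of those $j$ for which some defective $S_\alpha$ has Zariski dense image in $\Delta_j$. By Proposition \ref{Generic} this subset is unique and birational to $\Delta_j$; call it $S_j$. Choose an algebraic subset $\Theta\subset\Delta$ of dimension less than $d$ such that:
\begin{itemize}
\item $\Delta\setminus\Theta$ is the disjoint union of the sets $\Delta_j\setminus\Theta$;
\item $\Theta$ contains every $F(S_\alpha)$ of dimension less than $d$;
\item for $j\in I$, the map $F:S_j\setminus F^{-1}(\Theta)\to\Delta_j\setminus\Theta$ is biregular.
\end{itemize}
By induction we have $\sigma_0:\Theta\to\Theta'$.

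Put $K=\bigcup_{j\in I}q(S_j)$ and $E=\Theta\cup\bigcup_{j\in I}\Delta_j$. Apply Lemma \ref{Glue} to $K$ and the map $\sigma_0f:K\cap f^{-1}(\Theta)\to\Theta'$. This gives an algebraic set $E'=K\cup_{\sigma_0f}\Theta'$. The maps $f$ and $\sigma_0^{-1}$ induce a continuous bijection $E'\to E$; let $\sigma_1:E\to E'$ be the inverse homeomorphism. It is piecewise regular. Indeed on $\Theta$ it is $\sigma_0$ followed by $\Theta'\to E'$, and on $\Delta_j\setminus\Theta$ it is $q\circ(F|_{S_j})^{-1}$ followed by $K\to E'$. Moreover $\sigma_1f|_K$ is the map $K\to E'$, so it is piecewise regular as well.

Apply Lemma \ref{Glue} once more to get $\Delta'=\Delta\cup_{\sigma_1}E'$, with a piecewise regular homeomorphism $\sigma:\Delta\to\Delta'$. The map $\sigma f$ is piecewise regular on $K$ by construction, and on $f^{-1}(\Theta)$ by induction. The rest of $f^{-1}(\Delta)$ is covered by sets $q(S_\alpha^\circ)$ with $S_\alpha$ not defective. On those $q^{-1}$ is regular, so $\sigma f=\sigma Fq^{-1}$ is piecewise regular there too.
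\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $X$ from Theorem \ref{All}, and $f:X\to V$ as above. Put $D=f^{-1}(\Sigma)=q(G)$. Proposition \ref{Pinch} gives a homeomorphism $\sigma:\Sigma\to\Sigma'$ with $\sigma f:D\to\Sigma'$ piecewise regular. By Lemma \ref{Glue},
\[
Y=X\cup_{\sigma f}\Sigma'
\]
is an algebraic set, and $X\setminus\overline D$ is biregular to a Zariski open subset $U\subset Y$.

The map $f$ is a continuous surjection which is injective outside $D$. So $f$ and $\sigma^{-1}$ induce a semialgebraic homeomorphism $Y\to V$. The map $X\to Y$ is onto and $X\setminus\overline D$ is dense in $X$, so $U$ is dense in $Y$. Hence $Y$ is irreducible and $\R(Y)=\R(X)=\R(x_1,\dots,x_n)$.

Finally, $Y\setminus U$ is the union of the images of $\Sigma'$ and $\overline D\setminus D$. Both have dimension at most $n-2$, the second because $D$ is constructible of dimension at most $n-1$.
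\end{proof}

\begin{remark}
Semialgebraically homeomorphic polyhedra are PL homeomorphic \cite{SY}, and a PL manifold of dimension at most five has a unique smoothing. So the rational model $Y$ determines $M$ up to diffeomorphism. In particular Theorem \ref{Main} applies separately to each smooth structure on a $4$-manifold.
\end{remark}

\section{Manifolds of higher dimension}

Problem \ref{Prob} remains open for $n\ge6$. The bound $n\le5$ was used in three essential ways.

First, in Section 4 every center has codimension two or dimension less than $n/2$, and the map $S^4\to B\mathrm{Spin}$ is sufficiently connected. Secondly, Proposition \ref{Cover} starts from a totally algebraic model of $M$, and such a model does not exist in general in high dimensions \cite{BD}. Thirdly, the dimension counts (i) and (iv) in Proposition \ref{Generic} need $n\le5$.

The restriction to two operations is what makes the last of these counts possible. It guarantees that a contracted divisor either goes to a point or has curves as its general fibers. Lemma \ref{Glue} and the proof of Proposition \ref{Pinch} are valid in every dimension. So a manifold of any dimension has a rational model as soon as it admits maps $q$ and $F$ satisfying Proposition \ref{Cover}(1) and the conclusion of Proposition \ref{Generic}.

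\end{document}
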